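\documentclass[11pt,letterpaper,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\renewcommand{\labelenumi}{(\roman{enumi})}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Prob}{Prob}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\U}{\mathsf{U}}
\newcommand{\Sp}{\mathsf{Sp}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\proj}[1]{|#1\rangle\langle #1|}

\title[Geometry and Two-Way Capacities of Gaussian Channels]{Geometry and Two-Way Capacities of\\ Energy-Constrained Gaussian Channels}
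\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the two-way quantum capacity and the secret-key capacity of the pure-loss bosonic channel under a constraint on the mean photon number.
For transmissivity $\eta$ and mean photon number $E$, both equal $g(E)-g((1-\eta)E)$, where $g$ is the entropy of a thermal state.
The proof rests on the unitary symmetry that mixes parallel uses of the channel.
When many copies of an adaptive protocol run side by side, the channel in each round has this symmetry, and its typical part is dominated by an explicit multiple of a measure-and-prepare map.
The same argument gives the capacities of quantum-limited amplifiers and of multimode pure-loss channels, as well as a closed-form upper bound for channels with thermal noise.
We also compute the regularized relative entropy of entanglement of every two-mode squeezed thermal state.
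\end{abstract}

\maketitle

\section{Introduction}
\subsection{Background}
The pure-loss channel is the basic model of an optical fiber: each photon reaches the receiver with probability $\eta$ and is otherwise lost to the environment.
Suppose that the two ends may also exchange any amount of public classical communication.
The highest rate at which they can establish entanglement is the \emph{two-way quantum capacity} $Q_2$, and the highest rate at which they can establish a secret key is the \emph{secret-key capacity} $P_2\ge Q_2$.
The latter limits every point-to-point protocol for quantum key distribution.

Pirandola, Laurenza, Ottaviani, and Banchi~\cite{PLOB} found that
\begin{equation}\label{eq:PLOB}
  Q_2=P_2=-\log(1-\eta)
\end{equation}
if the sender has unlimited energy; see also Wilde, Tomamichel, and Berta~\cite{WTB}.
Their converse replaces the channel by teleportation through an infinitely squeezed state, and so it cannot take account of the energy that a protocol actually uses.

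Suppose instead that the sender may use at most $E$ photons per channel use on average.
The resulting capacities $Q_2(E)$ and $P_2(E)$ are known to satisfy
\begin{equation}\label{eq:gap}
  g(E)-g((1-\eta)E)\;\le\; Q_2(E)\;\le\; P_2(E)\;\le\;
  g\Bigl(\frac{1+\eta}{2}E\Bigr)-g\Bigl(\frac{1-\eta}{2}E\Bigr),
\end{equation}
where
\begin{equation*}
  g(x):=\varphi(1+x)-\varphi(x),\qquad \varphi(x):=x\log x,\qquad \varphi(0):=0 .
\end{equation*}
Logarithms are natural unless we state otherwise.
The lower bound is the reverse coherent information of Garc\'{\i}a-Patr\'on, Pirandola, Lloyd, and Shapiro~\cite{GPLS}; see also~\cite{PGBL}.
The upper bound is the squashed entanglement bound of Takeoka, Guha, and Wilde~\cite{TGW}, which was developed further by Goodenough, Elkouss, and Wehner~\cite{GEW} and by Davis, Shirokov, and Wilde~\cite{DSW}.

\subsection{Motivation}
Neither \eqref{eq:PLOB} nor the upper bound in \eqref{eq:gap} meets the lower bound at finite positive energy, and to our knowledge the value of the two capacities has remained open.
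The difficulty is adaptivity.
Each input may be non-Gaussian, may be entangled with the memories of both parties, and may depend on everything that they have learned so far.
The displacement symmetry that removes adaptivity in~\cite{PLOB} does not respect the energy constraint.

Several other problems on Gaussian channels have been solved recently.
Adesso~\cite{Ad}, Adesso, Lami, and Giovannetti~\cite{ALG}, and Gao and Adesso~\cite{GA} determine the entanglement cost of Gaussian states and the classical capacity of Gaussian channels.
For distillation and key agreement, Mishra and Wilde~\cite{MW} optimize relative entropy bounds over Gaussian reference states, and they show by example that the restriction to Gaussian references can increase the value.
The reference states that we use below are not Gaussian and are not products over copies.

Our geometric language follows the work of Ohsawa and Tronci~\cite{OT} on Gaussian wave packets.
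They showed that the covariance matrix is the equivariant momentum map of the symplectic group acting on the Siegel upper half space.
As a consequence, a quadratic Hamiltonian is \emph{collective} in the sense of Guillemin and Sternberg~\cite{GS}, and its dynamics reduces to a coadjoint orbit.

A similar structure appears in $N$ parallel uses of a channel.
They are symmetric under the unitary group $\U(N)$ that mixes the copies, and this symmetry does respect the energy.
Operators that are invariant under it are collective: they act only through the momentum map.
An input with given total photon number therefore leaves the channel no freedom beyond a few quantum numbers, which measure the covariance matrix and its coadjoint orbit.
An adaptive protocol does not use the channel in parallel, but $N$ independent runs of it do so in every round.

Several ingredients are borrowed.
The decomposition under $\U(N)$ is an instance of Howe duality~\cite{Ho}, and Leverrier~\cite{Le} used the same symmetry in security proofs for continuous-variable key distribution.
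Reading off a momentum map from the labels of representations goes back to Keyl and Werner~\cite{KW}, and the use of symmetry to compute entanglement measures goes back to Vollbrecht and Werner~\cite{VW}.
Christandl and M\"uller-Hermes~\cite{CM} bounded adaptive protocols by dominating a channel with an entanglement-breaking one.
Chiribella~\cite{Ch} compared the partial trace on symmetric subspaces with the measure-and-prepare map that we use.

\subsection{Main Results and Outline}
The main result, Theorem~\ref{thm:main}, states that the lower bound in \eqref{eq:gap} is the exact value of both capacities, for every transmissivity and every energy.
It also gives both capacities of the quantum-limited amplifier.
For every phase-insensitive Gaussian channel it gives an explicit upper bound $R(E)$.
Unless the channel is entanglement breaking, this bound lies strictly below that of~\cite{PLOB} at every finite energy.

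Section~\ref{sec:review} reviews the channels and the protocols.
Section~\ref{sec:momentum} shows how the momentum map labels the $N$-copy state space, and computes the weight that a certain separable state gives to each label (Theorem~\ref{thm:labels}).
Section~\ref{sec:collective} turns this into an operator inequality for $N$ parallel channel uses.
Section~\ref{sec:capacities} proves the main result and extends it to many modes (Corollary~\ref{cor:multimode}).
It also shows that $R(E)$ is a regularized relative entropy of entanglement (Theorem~\ref{thm:REE}).
We do not determine the capacities in the presence of thermal noise; there we obtain only the upper bound.

\section{Gaussian Channels and Two-Way Protocols}\label{sec:review}
This section fixes the setting, following~\cite{DSW} and~\cite{WTB}.

\subsection{Phase-Insensitive Channels}
Let $\eta\ge0$ and $y\ge\max\{0,\eta-1\}$.
The \emph{phase-insensitive Gaussian channel} $\cN=\cN_{\eta,y}$ acts on the characteristic function $\chi_\rho(\alpha)=\tr(\rho\, e^{\alpha\hat a^*-\bar\alpha\hat a})$ of a one-mode state by
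\begin{equation}\label{eq:channel}
  \chi_{\cN(\rho)}(\alpha)=\chi_\rho(\sqrt\eta\,\alpha)\exp\Bigl[-\Bigl(y+\frac{1-\eta}{2}\Bigr)|\alpha|^2\Bigr].
\end{equation}
It takes mean photon number $E$ to $\eta E+y$.
The channel is \emph{quantum-limited} if $y=\max\{0,\eta-1\}$; these are the pure-loss channels ($\eta\le1$) and the quantum-limited amplifiers ($\eta\ge1$).
A lossy channel with $\bar n$ thermal photons in its environment has $y=(1-\eta)\bar n$.
If $y\ge\eta$, then $\cN$ is a \emph{measure-and-prepare} map, i.e., a measurement followed by the preparation of a state that depends on the outcome: one measures by heterodyne detection and prepares a displaced thermal state.

A \emph{squeezed thermal state} is a centered Gaussian state of two modes $\hat a,\hat b$ with $\langle\hat a^2\rangle=\langle\hat b^2\rangle=\langle\hat a^*\hat b\rangle=0$ and $\langle \hat a\hat b\rangle\ge0$.
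It is determined by
\begin{equation*}
  a:=\langle\hat a^*\hat a\rangle,\qquad b:=\langle\hat b^*\hat b\rangle,\qquad c:=\langle\hat a\hat b\rangle .
\end{equation*}
If $c^2\le ab$, it is a mixture of products of coherent states.

The \emph{Choi state} $\rho_E$ of $\cN$ at energy $E$ is obtained by sending the second mode of
\begin{equation*}
  \sqrt{1-x}\,\sum_{m\ge0}x^{m/2}|m,m\rangle,\qquad x=\frac{E}{1+E},
\end{equation*}
through $\cN$.
It is the squeezed thermal state with
\begin{equation}\label{eq:choi}
  a=E,\qquad b=\eta E+y,\qquad c^2=\eta E(E+1).
\end{equation}

\subsection{Protocols and the Privacy Test}\label{ssec:protocols}
In a protocol with $n$ rounds, Alice and Bob start from a separable state.
In each round Alice sends one mode to Bob through the channel.
Before, between, and after the rounds they apply arbitrary local operations and classical communication (LOCC), and their memories may be infinite-dimensional.
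We write $E_r$ for the mean photon number of the mode sent in round $r$, averaged over all earlier measurement outcomes.
The energy constraint is
\begin{equation}\label{eq:constraint}
  \frac1n\sum_{r=1}^nE_r\le E .
\end{equation}

Let $\Phi_K$ be the projection onto $K^{-1/2}\sum_{m=1}^K|m,m\rangle$.
A \emph{private state} with $K$ key values~\cite{HHHO} has the form
\begin{equation*}
  \gamma=W(\Phi_K\otimes\vartheta)W^*,\qquad W=\sum_{m,m'}\proj{m,m'}\otimes W_{mm'},
\end{equation*}
where $\vartheta$ is a state of further systems held by Alice and Bob, and the $W_{mm'}$ are unitaries on those systems.
Producing a key that is secret from an eavesdropper who holds the environment and the public messages is equivalent to producing such a state~\cite{HHHO,WTB}.

We speak of an \emph{$(n,K,\varepsilon)$ protocol} if the final state $\omega$ has (squared) fidelity at least $1-\varepsilon$ with a private state with $K$ key values.
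The capacity $P_2(\cN,E)$ is the supremum of the rates $\liminf_n n^{-1}\log K$ of sequences of protocols that satisfy \eqref{eq:constraint} and have $\varepsilon\to0$.
The capacity $Q_2(\cN,E)$ is defined in the same way with $\gamma=\Phi_K$, so that $Q_2\le P_2$.

We call a positive trace-class operator \emph{separable} if it lies in the closed convex cone generated by product states.
LOCC maps preserve this cone, and so do measure-and-prepare maps from Alice to Bob.

The \emph{privacy test}~\cite{HHHO,WTB} of $\gamma$ is the projection $\Lambda:=W(\Phi_K\otimes I)W^*$.
It satisfies
\begin{equation}\label{eq:test}
  \tr(\Lambda\omega)\ge1-\varepsilon,\qquad
  \tr(\Lambda\sigma)\le\frac{\tr\sigma}{K}\quad\text{for separable }\sigma .
\end{equation}
The first inequality follows from $\tr(\Lambda\gamma)=1$ and the monotonicity of fidelity.
For the second, take unit vectors $\xi=\sum_m|m\rangle\otimes\xi_m$ and $\zeta=\sum_m|m\rangle\otimes\zeta_m$ of Alice and Bob.
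Then
\begin{equation*}
  \|\Lambda(\xi\otimes\zeta)\|=K^{-1/2}\Bigl\|\sum_mW_{mm}^*(\xi_m\otimes\zeta_m)\Bigr\|
  \le K^{-1/2}\sum_m\|\xi_m\|\,\|\zeta_m\|\le K^{-1/2}.
\end{equation*}

\section{The Momentum Map of Many Copies}\label{sec:momentum}
We first describe squeezed thermal states by their coadjoint orbits.
We then show that, for many copies, these orbits appear as the labels of irreducible representations of $\U(N)$.

\subsection{Coadjoint Orbits of Squeezed Thermal States}\label{ssec:orbits}
By~\cite[Theorem~3.2]{OT}, the covariance matrix $\Sigma$ of a Gaussian wave packet is a momentum map for the symplectic group, and its transformation rule $\Sigma\mapsto S\Sigma S^T$ is the coadjoint action.
The covariance matrix of a mixed state obeys the same rule.

We need the subgroup $\U(1,1)\subset\Sp(\R^4)$ that acts linearly on the column $(\hat a,\hat b^*)^T$.
The corresponding part of the momentum map is
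\begin{equation*}
  \mathbf J(\rho):=\begin{bmatrix}a+\frac12&c\\ \bar c&b+\frac12\end{bmatrix},
  \qquad\text{and } G\in\U(1,1)\text{ acts by }\ \mathbf J\mapsto G\,\mathbf J\,G^*.
\end{equation*}
For a squeezed thermal state $\rho$, the hyperbolic rotation with parameter $-r$, where $\tanh 2r=2c/(1+a+b)$, brings $\mathbf J(\rho)$ to a diagonal form $\operatorname{diag}(\nu_1+\frac12,\nu_2+\frac12)$.
The numbers $\nu_1,\nu_2$ label the coadjoint orbit.
By equivariance they are mean photon numbers, hence nonnegative, and
\begin{equation}\label{eq:normal}
  \rho=e^{r(\hat a^*\hat b^*-\hat a\hat b)}\,(\tau_{\nu_1}\otimes\tau_{\nu_2})\,e^{-r(\hat a^*\hat b^*-\hat a\hat b)},
\end{equation}
where $\tau_\nu$ is the thermal state with mean photon number $\nu$.
In particular, $\rho$ has entropy $g(\nu_1)+g(\nu_2)$.

We record the position on the orbit by $\kappa:=(1+\nu_1+\nu_2)\sinh^2r$, and we set $\kappa':=1+\nu_1+\nu_2+\kappa$.
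Then
\begin{equation}\label{eq:coordinates}
  a=\nu_1+\kappa,\qquad b=\nu_2+\kappa,\qquad c^2=\kappa\kappa' .
\end{equation}
Thus $\kappa<\kappa'$ are the roots of $X^2-(1+a+b)X+c^2$.

\subsection{The Dual Pair}\label{ssec:dual}
Take $N\ge2$ copies of the two modes.
We realize their Fock space by functions of $z,w\in\C^N$, with $\hat a_m^*=z_m$, $\hat b_m^*=w_m$, and orthogonal monomials of norm $\|z^\alpha w^\beta\|^2=\alpha!\,\beta!$.
A matrix $U\in\U(N)$ acts by $\Gamma(\bar U)\otimes\Gamma(U)$, where $\Gamma(U)$ is the passive transformation that mixes $N$ modes by $U$.
This action commutes with the entries of the momentum map summed over the copies:
\begin{equation*}
  \hat p:=\sum_m\hat a_m^*\hat a_m,\qquad \hat q:=\sum_m\hat b_m^*\hat b_m,\qquad
  L_+:=\sum_m\hat a_m^*\hat b_m^*,\qquad L_-:=\sum_m\hat a_m\hat b_m .
\end{equation*}

Let $V_{ij}$ be the space of polynomials of bidegree $(i,j)$ in $(z,w)$ that are annihilated by $L_-$.
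We use the following classical facts; see~\cite{Ho} and~\cite[Chapter~12]{Ru}.
The spaces $V_{ij}$ are irreducible and pairwise inequivalent under $\U(N)$, and the space of all polynomials of bidegree $(p,q)$ is the orthogonal sum
\begin{equation}\label{eq:decomposition}
  \bigoplus_{k=0}^{\min\{p,q\}}L_+^kV_{p-k,\,q-k}.
\end{equation}
We call $\ell=(i,j,k)$ a \emph{label}, and we always write $p=i+k$ and $q=j+k$.
Let $\Pi_\ell$ be the projection onto $L_+^kV_{ij}$.
Then $Q_{ij}:=\sum_k\Pi_{ijk}$ projects onto an isotypic component, so it commutes with every $\U(N)$-invariant operator.
From $[L_-,L_+]=N+\hat p+\hat q$ we obtain
\begin{equation}\label{eq:lowering}
  L_-L_+^kh=k(N+i+j+k-1)\,L_+^{k-1}h\qquad\text{for }h\in V_{ij}.
\end{equation}

For a unit vector $u\in\C^N$, let $u^p$ be the state with $p$ photons in the mode $u$.
The $p$-photon space of $N$ modes has dimension $d_p=\binom{N+p-1}{p}$, and these spaces are irreducible and pairwise inequivalent under $\U(N)$.
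We shall compare the channel with the separable states
\begin{equation*}
  \sigma_{pq}:=\int\proj{\bar u^p}\otimes\proj{u^q}\dd u ,
\end{equation*}
where $\mathrm{d}u$ is the uniform probability measure on the unit sphere.

\subsection{Typical Labels and their Weights}
Define a continuous function on $[0,\infty)^3$ by
\begin{equation}\label{eq:F}
  F(\nu_1,\nu_2,\kappa):=\varphi(\kappa)+\varphi(\kappa')-\varphi(a)-\varphi(b)-g(\nu_1)-g(\nu_2),
\end{equation}
with $\kappa'$, $a$, and $b$ as in Section~\ref{ssec:orbits}.
We write $(x)_s=x(x+1)\cdots(x+s-1)$.

\begin{theorem}\label{thm:labels}
Let $\rho$ be a squeezed thermal state with coordinates $(\nu_1,\nu_2,\kappa)$, and let $\Prob(\ell):=\tr(\Pi_\ell\rho^{\otimes N})$.
\begin{enumerate}
\item The label measures the momentum map: for every $\delta>0$ there is $\beta>0$ such that, for all large $N$,
\begin{equation*}
  \Prob\bigl(\|\ell/N-(\nu_1,\nu_2,\kappa)\|_\infty>\delta\bigr)\le e^{-\beta N}.
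\end{equation*}
\item The state $\sigma_{pq}$ equals $\sum_\ell\pi_\ell\,\Pi_\ell/\dim V_{ij}$, where the sum is over the labels of bidegree $(p,q)$ and
\begin{equation}\label{eq:weight}
  \pi_\ell=\frac{p!\,q!}{i!\,j!\,k!}\,\frac{(N-1)_i\,(N-1)_j}{(N-1)_{i+j}\,(N+i+j)_k}.
\end{equation}
\item We have $-\log\pi_\ell=NF(\ell/N)+O(\log N)$, uniformly for $\ell/N$ in a bounded set.
\end{enumerate}
\end{theorem}

\begin{proof}
By \eqref{eq:normal}, the state $\rho^{\otimes N}$ is obtained from $(\tau_{\nu_1}\otimes\tau_{\nu_2})^{\otimes N}$ by the unitary $e^{r(L_+-L_-)}$.
This unitary commutes with $\U(N)$, hence with every $Q_{ij}$.
So the pair $(i,j)$ has the same distribution in both states, just as the coadjoint orbit is the same.

In the thermal state, with $x_l=\nu_l/(1+\nu_l)$, the label $(i,j,k)$ has probability
\begin{equation*}
  (1-x_1)^N(1-x_2)^N\,x_1^{i+k}x_2^{j+k}\dim V_{ij}.
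\end{equation*}
There $k$ is geometric with ratio $x_1x_2<1$, which does not depend on $N$.
Moreover $i+k$ and $j+k$ are sums of $N$ independent geometric variables with means $\nu_1$ and $\nu_2$.
By the Chernoff bound, $(i,j)/N$ concentrates at $(\nu_1,\nu_2)$ exponentially fast.

In the state $\rho^{\otimes N}$, the number $p$ is a sum of $N$ independent geometric variables with mean $a$.
Hence $k/N=(p-i)/N$ concentrates exponentially fast at $a-\nu_1=\kappa$.
This proves (i).

The state $\sigma_{pq}$ is the $\U(N)$-average of the projection onto $v:=z_1^pw_1^q/\sqrt{p!\,q!}$.
The summands in \eqref{eq:decomposition} are irreducible and inequivalent, so Schur's lemma gives the form stated in (ii) with $\pi_\ell=\|\Pi_\ell v\|^2$.
This norm is computed in Appendix~\ref{app:weights}.

For (iii), rewrite \eqref{eq:weight} as
\begin{equation*}
  \pi_\ell=(N+i+j-1)\,\frac{p!\,q!\,(N+i-2)!\,(N+j-2)!}{i!\,j!\,k!\,(N-2)!\,(N+i+j+k-1)!}.
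\end{equation*}
Insert $\log m!=\varphi(m)-m+O(\log(m+2))$.
The arguments of the factorials in the numerator and in the denominator have the same sum, up to a constant.
Therefore the linear terms and the terms of order $N\log N$ cancel, and what remains is \eqref{eq:F}.
\end{proof}

For the channel $\cN_{\eta,y}$ with $y<\eta$, we define $R(E)=R_{\eta,y}(E)$ as the value of $F$ at the Choi state \eqref{eq:choi}.
For $y\ge\eta$ we set $R(E):=0$.

\begin{proposition}\label{prop:R}
\leavevmode
\begin{enumerate}
\item For a squeezed thermal state with $\theta:=c^2-ab>0$, we have $\theta\le\kappa$ and
\begin{equation}\label{eq:Fintegral}
  F=\int_0^\theta\log\frac{(\kappa-s)(\kappa'-s)}{(a-s)(b-s)}\dd s
   =\int_0^\theta\log\Bigl(1+\frac{\theta-s}{(a-s)(b-s)}\Bigr)\dd s .
\end{equation}
\item If $y<\eta$, then $R(0)=0$ and, for $E>0$,
\begin{equation}\label{eq:R}
  R(E)=\int_0^{\eta-y}E\log\Bigl(1+\frac{\eta-y-t}{(1-t)\,(y+(\eta-t)E)}\Bigr)\dd t .
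\end{equation}
The function $R$ is continuous, concave, and strictly increasing on $[0,\infty)$.
\item For quantum-limited channels,
\begin{align}
  R_{\eta,0}(E)&=g(E)-g((1-\eta)E)&&(\eta\le1),\label{eq:Rloss}\\
  R_{\eta,\eta-1}(E)&=g(\eta E+\eta-1)-g((\eta-1)(E+1))&&(\eta\ge1).\label{eq:Ramp}
\end{align}
\end{enumerate}
\end{proposition}

\begin{proof}
From \eqref{eq:coordinates} we get $\theta=\kappa-\nu_1\nu_2$, and so
\begin{equation*}
  \kappa-\theta=\nu_1\nu_2,\quad \kappa'-\theta=(1+\nu_1)(1+\nu_2),\quad
  a-\theta=\nu_1(1+\nu_2),\quad b-\theta=\nu_2(1+\nu_1).
\end{equation*}
The rule $\varphi(xx')=x\varphi(x')+x'\varphi(x)$ then gives
\begin{equation*}
  \varphi(\kappa-\theta)+\varphi(\kappa'-\theta)-\varphi(a-\theta)-\varphi(b-\theta)=g(\nu_1)+g(\nu_2).
\end{equation*}
Since $\int_0^\theta\log(x-s)\dd s=\varphi(x)-\varphi(x-\theta)-\theta$, this proves the first equality in \eqref{eq:Fintegral}.
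The second follows from $(\kappa-s)(\kappa'-s)=(a-s)(b-s)+\theta-s$.

For the Choi state we have $\theta=(\eta-y)E$, and the substitution $s=Et$ gives \eqref{eq:R}.
At $E=0$ we have $\nu_1=\kappa=0$, so $F=0$.
Continuity follows from that of $F$.
Note that $\eta-y\le\min\{1,\eta\}$.
With $\alpha(t):=(\eta-y-t)/(1-t)$, formula \eqref{eq:R} reads
\begin{equation}\label{eq:double}
  R(E)=\int_0^{\eta-y}\!\!\int_y^{y+\alpha(t)}\frac{E}{x+(\eta-t)E}\dd x\dd t .
\end{equation}
For $x>0$ the integrand is concave and strictly increasing in $E$, which proves (ii).

Finally, $g'(x)=\log(1+1/x)$.
For $y=0$ the integrand in \eqref{eq:R} is $Eg'((1-t)E)$, and for $y=\eta-1$ it is $Eg'(y+(\eta-t)E)$.
Integration gives (iii).
\end{proof}

\section{Collective Form of the Channel}\label{sec:collective}
By \eqref{eq:channel}, the channel $\cN^{\otimes N}$ commutes with conjugation by $\Gamma(U)$ for every $U\in\U(N)$.
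Its Choi operator is therefore invariant under the action of Section~\ref{ssec:dual}.
We now use this to carry Theorem~\ref{thm:labels} from Gaussian states over to arbitrary inputs.
For maps we write $\mathcal A\le\mathcal B$ if $\mathcal B-\mathcal A$ is completely positive.

\begin{proposition}\label{prop:block}
Let $\cN=\cN_{\eta,y}$, $0\le E<\infty$, and $\delta>0$.
For all large $N$ there are completely positive, trace-nonincreasing maps $\widetilde\cN_N$ and $\cM_N$ on $N$ modes with the following properties.
\begin{enumerate}
\item If $\varrho$ is any state of the input mode and an auxiliary system, and the input mode has mean photon number $E$, then
\begin{equation*}
  \bigl\|\cN^{\otimes N}(\varrho^{\otimes N})-\widetilde\cN_N(\varrho^{\otimes N})\bigr\|_1\to0\qquad\text{as }N\to\infty .
\end{equation*}
\item The map $\cM_N$ is measure-and-prepare, and
\begin{equation*}
  \widetilde\cN_N\le e^{N(R(E)+\delta)}\,\cM_N .
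\end{equation*}
\end{enumerate}
\end{proposition}

\begin{proof}
If $y\ge\eta$, take both maps equal to $\cN^{\otimes N}$.
If $E=0$, let both maps project onto the vacuum and then apply $\cN^{\otimes N}$.
So assume $y<\eta$ and $E>0$.
Let $(\nu_1,\nu_2,\kappa)$ be the coordinates of the Choi state $\rho_E$, and let $\Prob$ refer to $\rho_E^{\otimes N}$.

We begin by choosing the typical labels.
Take $\delta_1>0$ such that $F\le R(E)+\delta/2$ within $\|\cdot\|_\infty$-distance $2\delta_1$ of $(\nu_1,\nu_2,\kappa)$.
Let $\cL$ be the set of pairs $(i,j)$ with $|i/N-\nu_1|\le\delta_1$ and $|j/N-\nu_2|\le\delta_1$.
By Theorem~\ref{thm:labels}(i), there is $\beta>0$ with $\Prob((i,j)\notin\cL)\le e^{-\beta N}$ for large $N$.

The photon number $p$ has distribution $\Prob(p)=d_p\,x^p(1-x)^N$ with $x=E/(1+E)$.
Thus, for bounded $p/N$,
\begin{equation*}
  \frac1N\log\Prob(p)=g(p/N)+\frac pN\log x+\log(1-x)+O\Bigl(\frac{\log N}{N}\Bigr).
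\end{equation*}
The main term is continuous in $p/N$ and vanishes at $p/N=E$.
So we can choose $0<\delta_2\le\delta_1$ such that, for large $N$,
\begin{equation}\label{eq:conditional}
  \Prob\bigl((i,j)\notin\cL\,\big|\,p\bigr)\le e^{-\beta N/2}\qquad\text{whenever }|p/N-E|\le\delta_2 .
\end{equation}
Let $\cT$ be the set of labels with $(i,j)\in\cL$ and $|p/N-E|\le\delta_2$.
It has $O(N^3)$ elements.
Since $E=\nu_1+\kappa$, each of them satisfies $\|\ell/N-(\nu_1,\nu_2,\kappa)\|_\infty\le2\delta_1$.

Next we define $\widetilde\cN_N$.
Let $P_p$ project onto the $p$-photon inputs, and let $P$ be the sum of the $P_p$ with $|p/N-E|\le\delta_2$.
Using the Fock basis, form the Choi operator
\begin{equation*}
  C:=\sum_{\alpha,\alpha'}|\alpha\rangle\langle\alpha'|\otimes\cN^{\otimes N}\bigl(P|\alpha\rangle\langle\alpha'|P\bigr).
\end{equation*}
It is positive and of trace class, because $P$ has finite rank.
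It commutes with $\Gamma(\bar U)\otimes\Gamma(U)$, hence with $Q:=\sum_{(i,j)\in\cL}Q_{ij}$.
So $C$ is the sum of the positive invariant operators $QCQ$ and $C':=(I-Q)C(I-Q)$.
Let $\widetilde\cN_N$ and $\cN'_N$ be the completely positive maps with these Choi operators.
Their sum is $X\mapsto\cN^{\otimes N}(PXP)$, so both are trace-nonincreasing.

The partial trace of $C'$ over the output commutes with every $\Gamma(\bar U)$.
By Schur's lemma it equals $\sum_p m_pP_p$, where $m_p=\tr[C'(P_p\otimes I)]/d_p$.
For $|p/N-E|\le\delta_2$, the state $\rho_E^{\otimes N}$ conditioned on $p$ is $(P_p\otimes I)\,C\,(P_p\otimes I)/d_p$.
Thus $m_p$ is the conditional probability in \eqref{eq:conditional}; for all other $p$ it vanishes.
It follows that $\cN'_N$ maps \emph{every} state to an operator of trace at most $e^{-\beta N/2}$.
Together with the gentle measurement inequality, this gives
\begin{equation*}
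  \bigl\|\cN^{\otimes N}(\varrho^{\otimes N})-\widetilde\cN_N(\varrho^{\otimes N})\bigr\|_1
  \le2\sqrt{1-\tr(P\varrho^{\otimes N})}+e^{-\beta N/2}.
\end{equation*}
The photon numbers of the $N$ input modes are independent and identically distributed with mean $E$.
By the weak law of large numbers $\tr(P\varrho^{\otimes N})\to1$, which proves (i).

For (ii), note that $QCQ=TCT$ with $T:=\sum_{\ell\in\cT}\Pi_\ell$.
By the Cauchy--Schwarz inequality applied to $\|\sum_{\ell}C^{1/2}\Pi_\ell\,\xi\|^2$, we have
\begin{equation*}
  TCT\le|\cT|\sum_{\ell\in\cT}\Pi_\ell C\Pi_\ell .
\end{equation*}
By Schur's lemma $\Pi_\ell C\Pi_\ell$ is a multiple of $\Pi_\ell$, and its trace is at most $\tr[C(P_p\otimes I)]=d_p$.
Theorem~\ref{thm:labels}(ii) therefore yields
\begin{equation*}
  \Pi_\ell C\Pi_\ell\le\frac{d_p}{\dim V_{ij}}\,\Pi_\ell\le\frac{d_p\,\sigma_{pq}}{\pi_\ell}.
\end{equation*}
Now $d_p\sigma_{pq}$ is the Choi operator of the measure-and-prepare map
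\begin{equation*}
  \cM_{pq}(X):=d_p\int\langle u^p|X|u^p\rangle\,\proj{u^q}\dd u ,
\end{equation*}
which is trace-nonincreasing because $d_p\int\proj{u^p}\dd u=P_p$.
With $\cM_N:=|\cT|^{-1}\sum_{\ell\in\cT}\cM_{pq}$ we obtain
\begin{equation*}
  \widetilde\cN_N\le|\cT|^2\,\Bigl(\max_{\ell\in\cT}\pi_\ell^{-1}\Bigr)\,\cM_N .
\end{equation*}
By Theorem~\ref{thm:labels}(iii) and the choice of $\delta_1$, the logarithm of the factor is at most $N(R(E)+\delta/2)+O(\log N)$.
\end{proof}

\begin{remark}
For the pure-loss channel only the labels with $j=0$ occur, and $i$ is the number of lost photons.
Formula \eqref{eq:weight} then reduces to $\pi_\ell=d_i/d_p$.
The rate \eqref{eq:Rloss} is the exponential growth rate of $d_p/d_i$ for $p\approx NE$ and $i\approx N(1-\eta)E$.
\end{remark}

\section{Capacities under an Energy Constraint}\label{sec:capacities}
\subsection{Adaptive Protocols}
We first bound a single protocol of fixed length, in which the channel may change from round to round.

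\begin{proposition}\label{prop:converse}
Suppose that an $(n,K,\varepsilon)$ protocol with $\varepsilon<1$ uses the channel $\cN_r=\cN_{\eta_r,y_r}$ in round $r$, on an input of finite mean photon number $E_r$.
Then
\begin{equation}\label{eq:converse}
  (1-\varepsilon)\log K\le\sum_{r=1}^nR_{\eta_r,y_r}(E_r)+\log2 .
\end{equation}
\end{proposition}

\begin{proof}
Write $B$ for the sum on the right, and fix $0<\delta<1-\varepsilon$.
Let $\varrho_r$ be the state of all systems of Alice and Bob just before the channel acts in round $r$, and let $\omega$ be the final state.
Run $N$ independent copies of the protocol side by side.
In round $r$ the channel $\cN_r^{\otimes N}$ then acts on $\varrho_r^{\otimes N}$, and the final state is $\omega^{\otimes N}$.

Let $\widetilde\cN_{r,N}$ and $\cM_{r,N}$ be the maps of Proposition~\ref{prop:block} for $\cN_r$, $E_r$, and $\delta$.
Keep the initial state and all LOCC maps.
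Let $\widetilde\omega_N$ be the final operator when every $\cN_r^{\otimes N}$ is replaced by $\widetilde\cN_{r,N}$, and let $\sigma_N$ be the final operator when it is replaced by $\cM_{r,N}$.

To compare $\omega^{\otimes N}$ with $\widetilde\omega_N$, make the replacements one at a time, starting with the last round.
When round $r$ is replaced, its input is still $\varrho_r^{\otimes N}$.
All later maps are completely positive and trace-nonincreasing, so they do not increase the trace norm of a Hermitian operator.
Hence, by Proposition~\ref{prop:block}(i),
\begin{equation}\label{eq:close}
  \|\omega^{\otimes N}-\widetilde\omega_N\|_1\le\sum_{r=1}^n\bigl\|(\cN_r^{\otimes N}-\widetilde\cN_{r,N})(\varrho_r^{\otimes N})\bigr\|_1\to0
  \qquad(N\to\infty).
\end{equation}
The order $\le$ is preserved by composition with completely positive maps.
So Proposition~\ref{prop:block}(ii) gives
\begin{equation}\label{eq:dominated}
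  \widetilde\omega_N\le e^{N(B+n\delta)}\sigma_N .
\end{equation}
The operator $\sigma_N$ is separable and has trace at most one, since it is produced from a separable state by LOCC and measure-and-prepare maps.

Now apply the privacy test $\Lambda$ to each of the $N$ copies.
Let $A_N$ be the projection onto the event that at least $m:=\lceil(1-\varepsilon-\delta)N\rceil$ copies pass.
By \eqref{eq:test} and the law of large numbers, $\tr(A_N\omega^{\otimes N})\to1$.

On the other hand, $A_N$ is at most the sum of the projections $\Lambda^{\otimes S}\otimes I$ over all sets $S$ of $m$ copies.
Each $\Lambda^{\otimes S}$ is the privacy test of a private state with $K^m$ key values.
So \eqref{eq:test} gives $\tr(A_N\sigma_N)\le2^NK^{-m}$.
Combining this with \eqref{eq:close} and \eqref{eq:dominated}, we find
\begin{equation*}
  1-o(1)\le\tr(A_N\widetilde\omega_N)\le e^{N(B+n\delta)}\,2^NK^{-m}.
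\end{equation*}
Take logarithms, divide by $N$, and let $N\to\infty$ with $n$ fixed.
This gives
\begin{equation*}
  (1-\varepsilon-\delta)\log K\le B+n\delta+\log2 ,
\end{equation*}
and \eqref{eq:converse} follows as $\delta\to0$.
\end{proof}

We can now prove the main result.

\begin{theorem}\label{thm:main}
Let $0\le E<\infty$.
\begin{enumerate}
\item For the pure-loss channel of transmissivity $0\le\eta\le1$,
\begin{equation*}
  Q_2(\cN,E)=P_2(\cN,E)=g(E)-g((1-\eta)E).
\end{equation*}
\item For the quantum-limited amplifier of gain $\eta\ge1$,
\begin{equation*}
  Q_2(\cN,E)=P_2(\cN,E)=g(\eta E+\eta-1)-g((\eta-1)(E+1)).
\end{equation*}
\item For every phase-insensitive Gaussian channel,
\begin{equation*}
  Q_2(\cN_{\eta,y},E)\le P_2(\cN_{\eta,y},E)\le R_{\eta,y}(E).
\end{equation*}
\end{enumerate}
\end{theorem}

\begin{proof}
The function $R$ is concave and nondecreasing by Proposition~\ref{prop:R}.
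So \eqref{eq:constraint} and \eqref{eq:converse} give
\begin{equation*}
  (1-\varepsilon)\,\frac{\log K}{n}\le R(E)+\frac{\log2}{n}.
\end{equation*}
This proves (iii), and by Proposition~\ref{prop:R}(iii) also the upper bounds in (i) and (ii).

The lower bounds are known~\cite{GPLS,PGBL,WQ}; we recall the argument.
Using $E$ photons in every round, Alice and Bob can share copies of $\rho_E$.
The hashing inequality of Devetak and Winter~\cite{DW} states that entanglement can be distilled from a finite-dimensional state $\rho_{AB}$ at the rate $\max\{S(\rho_A),S(\rho_B)\}-S(\rho_{AB})$, where $S$ is the von Neumann entropy.
To apply it, each party keeps the part of its mode with at most $M$ photons and replaces the rest by the vacuum.
These states converge to $\rho_E$ as $M\to\infty$ and have bounded energy, so their entropies converge too~\cite{We}.
Hence
\begin{equation*}
  Q_2(\cN,E)\ge\max\{g(a),g(b)\}-g(\nu_1)-g(\nu_2).
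\end{equation*}
By \eqref{eq:choi} and \eqref{eq:coordinates}, the pure-loss channel has $(\nu_1,\nu_2)=((1-\eta)E,0)$, and the amplifier has $(\nu_1,\nu_2)=(0,(\eta-1)(E+1))$.
This gives the stated values.
\end{proof}

\begin{corollary}\label{cor:multimode}
Let $\cN=\cN_{\eta_1,y_1}\otimes\dots\otimes\cN_{\eta_M,y_M}$.
Suppose that the constraint $E$ is placed on the average energy $\sum_le_l\,\hat a_l^*\hat a_l$ per use, where $e_l>0$.
Then
\begin{equation*}
  Q_2(\cN,E)\le P_2(\cN,E)\le\max\Bigl\{\sum_{l=1}^MR_{\eta_l,y_l}(E_l)\ \Big|\ E_l\ge0,\ \sum_{l=1}^Me_lE_l\le E\Bigr\},
\end{equation*}
with equality throughout if every factor is quantum-limited.
\end{corollary}

\begin{proof}
One use of $\cN$ amounts to $M$ successive rounds with no LOCC between them.
Apply Proposition~\ref{prop:converse} to the resulting $nM$ rounds.
Let $E_l$ be the average input photon number of mode $l$, and use the concavity of each $R_{\eta_l,y_l}$.
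This gives the upper bound.
If every factor is quantum-limited, the bound is attained by using the protocols of Theorem~\ref{thm:main} on the modes separately.
\end{proof}

A passive linear network with vacuum environment is a product of pure-loss channels, up to passive unitaries at the input and the output.
The transmissivities are the squared singular values of its transfer matrix.
So Corollary~\ref{cor:multimode} gives both capacities of every such network under a constraint on the total photon number.

\begin{remark}
The rate in Theorem~\ref{thm:main}(ii) is also the energy-constrained quantum capacity of the amplifier without any classical assistance~\cite{WQ}.
Thus two-way communication does not help this channel at any energy.
\end{remark}

\subsection{Relative Entropy of Entanglement}
The function $F$ has a meaning for every squeezed thermal state.
Recall that the \emph{regularized relative entropy of entanglement} is
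\begin{equation*}
  E_R^\infty(\rho):=\lim_{N\to\infty}\frac1N\inf_{\sigma}D(\rho^{\otimes N}\|\sigma),
  \qquad D(\rho\|\sigma):=\tr\rho(\log\rho-\log\sigma),
\end{equation*}
where $\sigma$ ranges over all separable states of the $N$ copies.

\begin{theorem}\label{thm:REE}
Let $\rho$ be a squeezed thermal state.
If $c^2\le ab$, then $E_R^\infty(\rho)=0$.
Otherwise
\begin{equation*}
  E_R^\infty(\rho)=\kappa\log\kappa+\kappa'\log\kappa'-a\log a-b\log b-S(\rho),
\end{equation*}
where $\kappa$ and $\kappa'$ are the roots of $X^2-(1+a+b)X+c^2$.
In particular, $R(E)=E_R^\infty(\rho_E)$ for every phase-insensitive Gaussian channel.
\end{theorem}

The proof is in Appendix~\ref{app:REE}.
The theorem shows that no other choice of separable reference states for the Choi state can improve the bound in Theorem~\ref{thm:main}(iii).

\begin{remark}
Distillation from copies of $\rho_E$ is a particular protocol for the channel.
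So, for a quantum-limited channel, the distillable entanglement and the distillable key of $\rho_E$ both equal $R(E)=E_R^\infty(\rho_E)$.
This covers the two-mode squeezed vacuum with loss on one arm, at any finite squeezing.
\end{remark}

\subsection{Comparison with Earlier Bounds}
Table~\ref{tab:loss} compares the capacity of the pure-loss channel with the two earlier upper bounds.

\begin{table}[ht]
\centering
\begin{tabular}{cc|ccc}
$\eta$&$E$&$Q_2=P_2$&upper bound in \eqref{eq:gap}&$-\log_2(1-\eta)$\\ \hline
0.5&1&0.623&0.822&1.000\\
0.5&0.1&0.193&0.223&1.000\\
0.1&1&0.104&0.159&0.152\\
0.1&0.1&0.035&0.044&0.152
\end{tabular}
\medskip
\caption{The pure-loss channel, in bits per use.}\label{tab:loss}
\end{table}

Now let $y<\eta$ be arbitrary.
By \eqref{eq:double} and monotone convergence, $R(E)$ increases strictly to
\begin{equation*}
  R(\infty)=\int_0^{\eta-y}\frac{\eta-y-t}{(1-t)(\eta-t)}\dd t=
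  \begin{cases}
    -\log\bigl((1-\eta)\eta^{\bar n}\bigr)-g(\bar n),&\eta<1,\ y=(1-\eta)\bar n,\\
    y-1-\log y,&\eta=1,\\
    \log\bigl(\eta^{\bar n+1}/(\eta-1)\bigr)-g(\bar n),&\eta>1,\ y=(\eta-1)(\bar n+1).
  \end{cases}
\end{equation*}
These are the bounds of~\cite{PLOB} for the thermal-loss, additive-noise, and amplifier channels.
Theorem~\ref{thm:main}(iii) therefore improves each of them at every finite energy.
For example, if $\eta=0.5$, $\bar n=0.2$, and $E=1$, the bound falls from $0.420$ to $0.246$ bits per use.

At low energy, \eqref{eq:R} and concavity give, for $0<y<\eta$,
\begin{equation*}
  \frac{P_2(\cN,E)}{E}\le\int_0^{\eta-y}\log\Bigl(1+\frac{\eta-y-t}{(1-t)\,y}\Bigr)\dd t<\infty .
\end{equation*}
Thus any added noise makes the amount of secret key per transmitted photon bounded, whereas for the pure-loss channel it grows like $\eta\log(1/E)$ as $E\to0$.

\appendix

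\section{Weights of the Separable State}\label{app:weights}
Here we compute $\|\Pi_\ell v\|^2$ for $v=z_1^pw_1^q/\sqrt{p!\,q!}$, which completes the proof of \eqref{eq:weight}.
We write $x^{\underline s}=x(x-1)\cdots(x-s+1)$ and $\zeta:=\sum_{m\ge2}z_mw_m$.

The vector $v$ is fixed by the subgroup $\U(N-1)$ that acts on the last $N-1$ copies.
Hence $\Pi_\ell v=L_+^kh'$ for a $\U(N-1)$-invariant $h'\in V_{ij}$.
The invariant polynomials of bidegree $(i,j)$ are spanned by the $z_1^{i-s}w_1^{j-s}\zeta^s$, and
\begin{equation*}
  L_-\bigl(z_1^{i-s}w_1^{j-s}\zeta^s\bigr)=(i-s)(j-s)\,z_1^{i-s-1}w_1^{j-s-1}\zeta^s+s(N-2+s)\,z_1^{i-s}w_1^{j-s}\zeta^{s-1}.
\end{equation*}
So the condition $L_-h'=0$ makes $h'$ a multiple of
\begin{equation*}
  h:=\sum_{s=0}^{\min\{i,j\}}(-1)^s\frac{i^{\underline s}\,j^{\underline s}}{s!\,(N-1)_s}\,z_1^{i-s}w_1^{j-s}\zeta^s .
\end{equation*}
The terms of this sum are orthogonal, and $\|\zeta^s\|^2=s!\,(N-1)_s$.
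The Chu--Vandermonde identity gives
\begin{equation*}
  \|h\|^2=i!\,j!\sum_s\frac{i^{\underline s}\,j^{\underline s}}{s!\,(N-1)_s}
  =i!\,j!\,\frac{(N-1)_{i+j}}{(N-1)_i\,(N-1)_j}.
\end{equation*}
By \eqref{eq:lowering} we have $\|L_+^kh\|^2=k!\,(N+i+j)_k\,\|h\|^2$.
Finally,
\begin{equation*}
  \langle L_+^kh,v\rangle=\langle h,L_-^kv\rangle=\frac{\sqrt{p!\,q!}}{i!\,j!}\,\langle h,z_1^iw_1^j\rangle=\sqrt{p!\,q!}.
\end{equation*}
Therefore $\|\Pi_\ell v\|^2=p!\,q!/\|L_+^kh\|^2$, which is \eqref{eq:weight}.

\section{Derivation of the Relative Entropy of Entanglement}\label{app:REE}
Here we prove Theorem~\ref{thm:REE}.
If $c^2\le ab$ the state is separable, so assume $\theta=c^2-ab>0$.
The stated formula is then $F=F(\nu_1,\nu_2,\kappa)$.
Probabilities and expectations refer to the distribution of the label in $\rho^{\otimes N}$.

For the upper bound, take the separable state $\sigma:=\sum_{p,q}\Prob(p,q)\,\sigma_{pq}$.
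By Theorem~\ref{thm:labels}(ii),
\begin{equation*}
  -\tr(\rho^{\otimes N}\log\sigma)=\mathbb E[\log\dim V_{ij}]+H(p,q)+\mathbb E[-\log\pi_\ell],
\end{equation*}
where $H(p,q)\le g(Na)+g(Nb)=O(\log N)$ is the Shannon entropy of $(p,q)$.
The state $\rho^{\otimes N}$ is $\U(N)$-invariant.
On each isotypic component it is therefore the tensor product of the maximally mixed state on $V_{ij}$ with a positive operator, and so $S(\rho^{\otimes N})\ge\mathbb E[\log\dim V_{ij}]$.
Hence
\begin{equation*}
  D(\rho^{\otimes N}\|\sigma)\le\mathbb E[-\log\pi_\ell]+O(\log N).
\end{equation*}
By Theorem~\ref{thm:labels}, $-N^{-1}\log\pi_\ell$ converges to $F$ in probability.
With $m:=i+j+k\le p+q$, formula \eqref{eq:weight} also gives
\begin{equation*}
  1\ge\pi_\ell\ge\frac{i!\,j!\,k!}{(N)_m}\ge3^{-m}\,2^{-N-m}.
\end{equation*}
Since $(p+q)/N$ has bounded second moment, the variables $-N^{-1}\log\pi_\ell$ are uniformly integrable.
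Their expectations thus converge to $F$, and $E_R^\infty(\rho)\le F$.

For the lower bound, let $\xi(z)$ and $\chi(w)$ be homogeneous polynomials of degrees $p$ and $q$ and of norm at most one.
We have
\begin{equation*}
  L_-^s=\sum_{|\alpha|=s}\frac{s!}{\alpha!}\,\partial_z^\alpha\partial_w^\alpha,
  \qquad
  \sum_{|\alpha|=s}\frac{s!}{\alpha!}\,\|\partial_z^\alpha\xi\|^2=p^{\underline s}\,\|\xi\|^2 .
\end{equation*}
The triangle and Cauchy--Schwarz inequalities then give $\|L_-^s(\xi\otimes\chi)\|^2\le p^{\underline s}\,q^{\underline s}$.
By \eqref{eq:lowering}, the positive operator $L_+^sL_-^s$ acts on the range of $\Pi_\ell$ as the scalar $k^{\underline s}\,(N+i+j+k-1)^{\underline s}$.
The component of bidegree $(p,q)$ of a product vector is again a product vector.
So every separable state $\sigma$ satisfies
\begin{equation}\label{eq:sepbound}
  \tr(\Pi_\ell\sigma)\le\prod_{l=0}^{s-1}\frac{(p-l)(q-l)}{(k-l)(N+i+j+k-1-l)}\qquad\text{for every } s\le k .
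\end{equation}

Fix $0<\theta'<\theta$ and $\delta>0$, and take $s=\lfloor N\theta'\rfloor$.
Let $T$ be the sum of the $\Pi_\ell$ with $\|\ell/N-(\nu_1,\nu_2,\kappa)\|_\infty\le\delta'$.
Since $\theta'<\kappa\le\min\{a,b\}$, for small $\delta'$ we have $s\le k$ for all these labels, and all factors in \eqref{eq:sepbound} are at least a fixed multiple of $N$.
The logarithm of the product is a Riemann sum, and there are only $O(N^3)$ labels.
So, for $\delta'$ small enough and $N$ large,
\begin{equation*}
  -\frac1N\log\tr(T\sigma)\ge\int_0^{\theta'}\log\frac{(\kappa-t)(\kappa'-t)}{(a-t)(b-t)}\dd t-\delta
\end{equation*}
for all separable states $\sigma$.
By Theorem~\ref{thm:labels}(i), $\tr(T\rho^{\otimes N})\to1$.
Monotonicity of the relative entropy under the measurement $\{T,I-T\}$ gives
\begin{equation*}
  D(\rho^{\otimes N}\|\sigma)\ge-\tr(T\rho^{\otimes N})\log\tr(T\sigma)-\log2 .
\end{equation*}
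Divide by $N$, and let $N\to\infty$, then $\delta\to0$, and then $\theta'\to\theta$.
By \eqref{eq:Fintegral} we obtain $E_R^\infty(\rho)\ge F$.
\qed

\begin{thebibliography}{99}

\bibitem{Ad} G.~Adesso, Optimality of Gaussian entanglement of formation, arXiv:2608.01909 (2026).

\bibitem{ALG} G.~Adesso, L.~Lami, and V.~Giovannetti, Classical capacity of single-mode bosonic Gaussian channels, arXiv:2610.22308 (2026).

\bibitem{Ch} G.~Chiribella, On quantum estimation, quantum cloning and finite quantum de Finetti theorems, \emph{Lecture Notes in Computer Science} 6519 (2011), 9--25.

\bibitem{CM} M.~Christandl and A.~M\"uller-Hermes, Relative entropy bounds on quantum, private and repeater capacities, \emph{Commun. Math. Phys.} 353 (2017), 821--852.

\bibitem{DSW} N.~Davis, M.~E. Shirokov, and M.~M. Wilde, Energy-constrained two-way assisted private and quantum capacities of quantum channels, \emph{Phys. Rev. A} 97 (2018), 062310.

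\bibitem{DW} I.~Devetak and A.~Winter, Distillation of secret key and entanglement from quantum states, \emph{Proc. R. Soc. A} 461 (2005), 207--235.

\bibitem{GA} Y.~Gao and G.~Adesso, Entanglement cost and classical capacity of multimode Gaussian states and channels, arXiv:2611.22915 (2026).

\bibitem{GPLS} R.~Garc\'{\i}a-Patr\'on, S.~Pirandola, S.~Lloyd, and J.~H. Shapiro, Reverse coherent information, \emph{Phys. Rev. Lett.} 102 (2009), 210501.

\bibitem{GEW} K.~Goodenough, D.~Elkouss, and S.~Wehner, Assessing the performance of quantum repeaters for all phase-insensitive Gaussian bosonic channels, \emph{New J. Phys.} 18 (2016), 063005.

\bibitem{GS} V.~Guillemin and S.~Sternberg, The moment map and collective motion, \emph{Ann. Physics} 127 (1980), 220--253.

\bibitem{HHHO} K.~Horodecki, M.~Horodecki, P.~Horodecki, and J.~Oppenheim, General paradigm for distilling classical key from quantum states, \emph{IEEE Trans. Inf. Theory} 55 (2009), 1898--1929.

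\bibitem{Ho} R.~Howe, Remarks on classical invariant theory, \emph{Trans. Amer. Math. Soc.} 313 (1989), 539--570.

\bibitem{KW} M.~Keyl and R.~F. Werner, Estimating the spectrum of a density operator, \emph{Phys. Rev. A} 64 (2001), 052311.

\bibitem{Le} A.~Leverrier, Security of continuous-variable quantum key distribution via a Gaussian de Finetti reduction, \emph{Phys. Rev. Lett.} 118 (2017), 200501.

\bibitem{MW} H.~K. Mishra and M.~M. Wilde, Gaussian entanglement and quantum communication: geodesic optimization and multimode bounds, arXiv:2610.18827 (2026).

\bibitem{OT} T.~Ohsawa and C.~Tronci, Geometry and dynamics of Gaussian wave packets and their Wigner transforms, arXiv:1611.04081 (2016).

\bibitem{PGBL} S.~Pirandola, R.~Garc\'{\i}a-Patr\'on, S.~L. Braunstein, and S.~Lloyd, Direct and reverse secret-key capacities of a quantum channel, \emph{Phys. Rev. Lett.} 102 (2009), 050503.

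\bibitem{PLOB} S.~Pirandola, R.~Laurenza, C.~Ottaviani, and L.~Banchi, Fundamental limits of repeaterless quantum communications, \emph{Nat. Commun.} 8 (2017), 15043.

\bibitem{Ru} W.~Rudin, \emph{Function Theory in the Unit Ball of $\C^n$}, Springer, 1980.

\bibitem{TGW} M.~Takeoka, S.~Guha, and M.~M. Wilde, The squashed entanglement of a quantum channel, \emph{IEEE Trans. Inf. Theory} 60 (2014), 4987--4998.

\bibitem{VW} K.~G.~H. Vollbrecht and R.~F. Werner, Entanglement measures under symmetry, \emph{Phys. Rev. A} 64 (2001), 062307.

\bibitem{We} A.~Wehrl, General properties of entropy, \emph{Rev. Mod. Phys.} 50 (1978), 221--260.

\bibitem{WQ} M.~M. Wilde and H.~Qi, Energy-constrained private and quantum capacities of quantum channels, \emph{IEEE Trans. Inf. Theory} 64 (2018), 7802--7827.

\bibitem{WTB} M.~M. Wilde, M.~Tomamichel, and M.~Berta, Converse bounds for private communication over quantum channels, \emph{IEEE Trans. Inf. Theory} 63 (2017), 1792--1817.

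\end{thebibliography}

\end{document}
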